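\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\bG}{\overline{G}}
\newcommand{\bP}{\overline{P}}
\newcommand{\bV}{\overline{V}}
\newcommand{\bX}{\overline{X}}
\newcommand{\coneoff}[1]{\widehat{#1}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\inj}{inj}

\title[Continuity of simplicial volume]{Coning off, Dehn filling, and the continuity of simplicial volume}
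\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the $\ell^1$--seminorm on homology is continuous under Dehn filling, for every relatively hyperbolic pair and in every degree at least two. In particular, the simplicial volumes of long fillings of a cusped hyperbolic $n$--manifold $M$ converge to $\Vol(M)/v_n$ and form a well-ordered set. This extends Thurston's convergence theorem to all dimensions and answers a question of Fujiwara and Manning.

For a hyperbolic manifold with totally geodesic boundary, we identify the asymptotic simplicial volume of the cone-offs of its finite regular covers. Group-theoretically, we deduce that a homology class of a hyperbolic group keeps almost all of its norm in some torsion quotient.
\end{abstract}

\maketitle

\section{Introduction}

Thurston's theory of Dehn filling \cite{Thurston} has a geometric part and a volumetric part. Long fillings of a cusped hyperbolic $3$--manifold are hyperbolic, and their volumes approach the volume of the original manifold from below. The geometric part has been extended a long way. Mosher and Sageev \cite{MS} coned off cusps in all dimensions, Fujiwara and Manning \cite{FM1} filled them along subtori, and Kelln and Manning \cite{KM} coned off totally geodesic boundary components. Osin \cite{Osin} and Groves and Manning \cite{GM} proved a version for relatively hyperbolic groups.

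The filled spaces are in general not hyperbolic manifolds, so the volumetric part has to be phrased in terms of Gromov's simplicial volume \cite{Gromov}. Fujiwara and Manning \cite{FM2} showed that a $2\pi$--filling of a cusped hyperbolic $n$--manifold $M$ has positive simplicial volume, at most $\Vol(M)/v_n$. Here $v_n$ is the volume of the regular ideal simplex. They asked whether long fillings approach this bound, and whether the inequality is strict. Franceschini \cite{Franceschini} extended the upper bound to algebraic fillings. To our knowledge no matching lower bound was known for $n\ge4$. The difficulty is that an efficient cycle in the filled space may consist of very long simplices, so it need not resemble any cycle in $M$.

In this paper we prove convergence. The proof uses only coarse geometry, and it applies to every homology class of every relatively hyperbolic pair. It covers both the fillings of \cite{FM1} and the cone-offs of \cite{KM}. Petrosyan and Sun \cite{PS} have an analogous theorem for $L^2$--Betti numbers of virtually special groups. We need no such hypothesis, and we recall that the cone-offs of \cite{KM} may have non-cubulable fundamental group \cite{MR}.

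\subsection{Statement of main theorems}
We begin with the seminorm. It counts simplices whose vertices are peripheral cosets.

\begin{definition}\label{def:norm}
For a set $V$, let $C_k(V)$ be the real vector space spanned by the symbols $[v_0,\dots,v_k]$, $v_i\in V$, which are alternating in their entries. Give it the usual boundary operator, and let $|c|$ be the sum of the absolute values of the coefficients of $c$. If a group $\Gamma$ acts on $V$, we write $H_k(V;\Gamma)$ for the homology of the coinvariants $C_*(V)_\Gamma$, and $\|\cdot\|$ for the induced seminorm.

For a group $G$ and a nonempty family of subgroups $\cP=\{P_1,\dots,P_m\}$, we put $V=\bigsqcup_i G/P_i$ and $H_k^{\id}(G,\cP)=H_k(V;G)$.
\end{definition}

Throughout, a \emph{relatively hyperbolic pair} $(G,\cP)$ consists of a finitely generated group which is hyperbolic relative to a nonempty finite family of finitely generated subgroups.

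\begin{definition}
Given normal subgroups $N_i\lhd P_i$, let $K$ be the normal closure of $\bigcup N_i$ in $G$. The \emph{Dehn filling} with kernels $N_i$ is $\bG=G/K$, together with the family $\overline\cP$ of images $\bP_i$ of the $P_i$. A statement holds for \emph{all sufficiently long} fillings if there is a finite set $F\subset G\smallsetminus\{1\}$ such that it holds whenever every $N_i$ misses $F$.

The quotient map $q\colon V\to\bV=K\backslash V=\bigsqcup_i\bG/\bP_i$ induces a map $q_*\colon H_k^{\id}(G,\cP)\to H_k^{\id}(\bG,\overline\cP)$.
\end{definition}

\begin{thmA}\label{thm:A}
Let $(G,\cP)$ be a relatively hyperbolic pair, let $n\ge2$ and $\varepsilon>0$, and let $A$ be a finite-dimensional subspace of $H_n^{\id}(G,\cP)$. Then for all sufficiently long fillings and all $\alpha\in A$,
\[ \|q_*\alpha\|\le\|\alpha\|\le(1+\varepsilon)\|q_*\alpha\|. \]
\end{thmA}

When the peripheral subgroups are amenable, this is a statement about the usual Gromov norm on group homology.

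\begin{corollary}\label{cor:amenable}
Let $(G,\cP)$ be a relatively hyperbolic pair with every $P_i$ amenable. Let $\alpha\in H_n(G;\R)$ with $n\ge 2$, and let $\varepsilon>0$. For all sufficiently long fillings, the image of $\alpha$ in $H_n(\bG;\R)$ has norm at least $(1-\varepsilon)\|\alpha\|$.
\end{corollary}
\begin{proof}
By Lemma~\ref{lem:amenable} below, the natural maps $H_n(G;\R)\to H_n^{\id}(G,\cP)$ and $H_n(\bG;\R)\to H_n^{\id}(\bG,\overline\cP)$ preserve seminorms. They commute with the quotient maps, so Theorem~\ref{thm:A} applies.
\end{proof}

\begin{corollary}\label{cor:torsion}
Let $G$ be a hyperbolic group, let $\alpha\in H_n(G;\R)$ with $n\ge2$, and let $\varepsilon>0$. Then $G$ has a torsion quotient $Q$ in which the image of $\alpha$ has norm at least $(1-\varepsilon)\|\alpha\|$.
\end{corollary}
\begin{proof}
We may assume that $\|\alpha\|>0$ and $\varepsilon<1$. Enumerate $G$ as $g_1,g_2,\dots$, and define hyperbolic quotients $G=G_0\to G_1\to\cdots$ as follows. If $g_k$ has finite order in $G_{k-1}$, let $G_k=G_{k-1}$. Otherwise $G_{k-1}$ is hyperbolic relative to the maximal virtually cyclic subgroup $E$ containing $g_k$ \cite{Bowditch}, and there are arbitrarily large $m$ with $\langle g_k^m\rangle\lhd E$. For large such $m$ the corresponding filling $G_k$ is hyperbolic (Theorem~\ref{thm:filling}). By Corollary~\ref{cor:amenable} we may also arrange that passing to $G_k$ multiplies the norm of the class by at least $1-2^{-k}\varepsilon$.

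The direct limit $Q$ is a torsion group. A cycle representing the image of $\alpha$ in the bar complex of $Q$ lifts, with the same coefficients, to a cycle representing its image in some $G_k$. The estimate follows.
\end{proof}

The next corollary is an analog of the J\o rgensen--Thurston theorem.

\begin{corollary}\label{cor:wellordered}
Let $(G,\cP)$ be a relatively hyperbolic pair with every $P_i$ virtually polycyclic, and let $\alpha\in H_n^{\id}(G,\cP)$ with $n\ge2$. The numbers $\|q_*\alpha\|$, taken over all sufficiently long fillings, form a closed and well-ordered subset of $\R$.
\end{corollary}
\begin{proof}
Fix a finite set $F$ for which Theorem~\ref{thm:filling}\eqref{itm:relhyp} holds, and consider a sequence of fillings whose kernels $N_i^k$ miss $F$. After passing to a subsequence, the characteristic function of $N_i^k$ converges pointwise to that of a normal subgroup $N_i^\infty$, which also misses $F$. Since $N_i^\infty$ is finitely generated, it lies in $N_i^k$ for large $k$. The $k$th filling is then a filling of the relatively hyperbolic pair defined by the $N_i^\infty$, and its kernels $N_i^k/N_i^\infty$ eventually miss any given finite set of nontrivial elements.

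Let $a_k$ and $a_\infty$ be the corresponding seminorms. By Theorem~\ref{thm:A}, $a_k\le a_\infty$ for large $k$ and $a_k\to a_\infty$. So the set is closed and contains no infinite strictly decreasing sequence.
\end{proof}

We now turn to manifolds. Let $M$ be a compact connected oriented $n$--manifold, $n\ge2$, whose boundary is nonempty and $\pi_1$--injective. Let $G=\pi_1M$, and let $P_i$ be the fundamental group of the boundary component $\partial_iM$. The fundamental class of $M$ determines a class $[M]_{\id}\in H_n^{\id}(G,\cP)$, as we explain in Section~\ref{sec:B}. We write $\|M\|_{\id}$ for its seminorm. This is a group-theoretic form of the ideal simplicial volume of Frigerio and Moraschini \cite{FrM}; we will not need to compare the two definitions.

\begin{definition}\label{def:filling}
A \emph{filling} of $M$ is a space $Z$ obtained by attaching to $M$ the mapping cylinders of $\pi_1$--surjective maps $\partial_iM\to B_i$, where each $B_i$ is a finite connected complex of dimension at most $n-2$. Its \emph{kernels} are the kernels of $P_i\to\pi_1B_i$. The isomorphism $H_n(Z)\cong H_n(M,\partial M)$ gives $Z$ a fundamental class, whose $\ell^1$--seminorm is the \emph{simplicial volume} $\|Z\|$. When every $B_i$ is a point, $Z$ is the \emph{cone-off} $\coneoff{M}$.
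\end{definition}

\begin{thmA}\label{thm:B}
Let $M$ be as above, and suppose $(G,\cP)$ is relatively hyperbolic.
\begin{enumerate}
\item\label{itm:B1} Let $M_k\to M$ be regular covers of finite degree $d_k$, such that each nontrivial element of each $P_i$ lies in only finitely many of the groups $\pi_1M_k$. Then
\[ \|\coneoff{M}_k\|\le d_k\|M\|_{\id}\quad\text{and}\quad\lim_{k\to\infty}\frac{\|\coneoff{M}_k\|}{d_k}=\|M\|_{\id}. \]
\item\label{itm:B2} Suppose that the $P_i$ are amenable. Let $Z_k$ be fillings of $M$, such that each nontrivial element of each $P_i$ lies in only finitely many of their kernels. Then
\[ \|Z_k\|\le\|M,\partial M\|\quad\text{and}\quad\lim_{k\to\infty}\|Z_k\|=\|M,\partial M\|. \]
\end{enumerate}
\end{thmA}

\begin{corollary}\label{cor:KM}
Let $M$ be a compact oriented hyperbolic manifold with nonempty totally geodesic boundary. For regular covers $M_k$ of finite degree $d_k$ with $\inj(\partial M_k)\to\infty$, the ratios $\|\coneoff{M}_k\|/d_k$ converge to $\|M\|_{\id}$. This limit is positive and does not depend on the covers.
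\end{corollary}
\begin{proof}
The boundary subgroups form a malnormal quasi-convex family in a hyperbolic group, so the pair is relatively hyperbolic \cite{Bowditch} and Theorem~\ref{thm:B}\eqref{itm:B1} applies. For large $k$ the space $\coneoff{M}_k$ is negatively curved, by \cite[Theorem A]{KM}. Its fundamental class is therefore a nonzero class of a hyperbolic group, and has positive norm by Mineyev's theorem \cite{Mineyev}. Hence $\|M\|_{\id}\ge\|\coneoff{M}_k\|/d_k>0$.
\end{proof}

\begin{corollary}\label{cor:FM}
Let $M$ be an oriented finite-volume hyperbolic $n$--manifold, $n\ge3$, with torus cusps. Let $M(T_1,\dots,T_m)$ be obtained by filling the $i$th cusp along a totally geodesic subtorus $T_i$ of positive dimension, as in \cite{FM1}. As the systoles of all the $T_i$ tend to infinity,
\[ \|M(T_1,\dots,T_m)\|\longrightarrow\frac{\Vol(M)}{v_n}. \]
Moreover, the simplicial volumes of all sufficiently long fillings of $M$ form a well-ordered set.
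\end{corollary}
\begin{proof}
The compact core of $M$ has relative simplicial volume $\Vol(M)/v_n$ \cite{Gromov,Thurston,FM2}. Apply Theorem~\ref{thm:B}\eqref{itm:B2} with $B_i$ the quotient of the $i$th cusp torus by $T_i$. The last statement follows from Corollary~\ref{cor:wellordered} and Lemma~\ref{lem:fillingclass}.
\end{proof}

For example, the aspherical homology $4$--spheres of Ratcliffe and Tschantz \cite{RT} are fillings of a cusped hyperbolic manifold of Euler characteristic $2$. As the slopes become long, their simplicial volumes converge to $8\pi^2/(3v_4)$.

\begin{remark}
We do not decide the other question of \cite{FM2}, namely whether $\|M(T_1,\dots,T_m)\|$ is \emph{strictly} less than $\Vol(M)/v_n$ for $n\ge4$.
\end{remark}

Theorem~\ref{thm:A} is proved by constructing a chain map which goes backwards, from the filling to the original group. We cut each simplex along the horoballs which its edges penetrate beyond a threshold. The pieces are shallow, so they lift. For most thresholds there is at most one nondegenerate piece, and averaging over thresholds gives a map of norm close to $1$. Cutting along peripheral cosets is also how Hull and Osin \cite{HO} and Frigerio, Pozzetti and Sisto \cite{FPS} extend quasi-cocycles. To make the cuts fit together exactly, we use the modified projections and standard paths of Bestvina, Bromberg, Fujiwara and Sisto \cite{BBFS}.

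\section{Preliminaries}

\subsection{Cusped spaces}
Fix a relatively hyperbolic pair $(G,\cP)$, and a finite generating set which contains generators of each $P_i$. The \emph{cusped space} $X$ of \cite{GM} is the Cayley graph with a combinatorial horoball attached along each coset $v\in V$. It is a locally finite graph. The \emph{depth} of a vertex is its distance from the Cayley graph. The group $G$ acts freely on the vertices, with finitely many orbits of each depth.

For a filling, let $\bX$ be the cusped space of $(\bG,\overline\cP)$ with respect to the image of the generating set. It is the quotient $K\backslash X$, with loops removed and multiple edges identified. We also write $q$ for the depth-preserving map $X\to\bX$. We say that a graph is \emph{$\delta$--hyperbolic} if its geodesic triangles are $\delta$--thin in the tripod sense, and we always take $\delta\ge1$.

\begin{theorem}\label{thm:filling}
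There is a $\delta$ with the following property. For every $R$, all sufficiently long fillings satisfy:
\begin{enumerate}
\item\label{itm:relhyp} $\bP_i\cong P_i/N_i$, and $(\bG,\overline\cP)$ is relatively hyperbolic;
\item\label{itm:delta} $\bX$ is $\delta$--hyperbolic;
\item\label{itm:displace} each nontrivial element of $K$ moves each vertex of $X$ of depth at most $R$ by more than $R$.
\end{enumerate}
\end{theorem}
\begin{proof}
Item \eqref{itm:relhyp} is the Dehn filling theorem \cite{Osin,GM}, and item \eqref{itm:delta} is \cite[Proposition 2.3]{AGM} (see also \cite{GMS}). The Dehn filling theorem also says that $K$ misses any given finite subset of $G\smallsetminus\{1\}$ once the filling is long enough. Only finitely many conjugacy classes of $G$ move some vertex of depth at most $R$ by at most $R$. Since $K$ is normal, \eqref{itm:displace} follows.
\end{proof}

\begin{remark}\label{rem:lifting}
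Suppose that \eqref{itm:displace} holds with $R\ge2$. Then a path in $\bX$ of depth less than $R$ has a unique lift to $X$ starting at any given lift of its first vertex. If the path is closed and has length at most $R$, then its lifts are closed.
\end{remark}

\subsection{Projections}\label{ss:proj}
Consider a filling for which $\bX$ is $\delta$--hyperbolic. For $L$ large in terms of $\delta$, the part $H_v$ of the horoball over $v\in\bV$ lying at depth at least $L$ is convex \cite[Lemma 3.26]{GM}. Distinct sets $H_v$ are at distance at least $2L$. We use the same notation $H_v$, $v\in V$, for the corresponding subsets of $X$.

Let $\pi_v(x)$ be the set of vertices of $H_v$ closest to the vertex $x$. For $a\neq v$ let $\pi_v(a)=\bigcup_{x\in H_a}\pi_v(x)$. This set lies at depth $L$. For $a,b\ne v$ put
\[ d^\pi_v(a,b)=\diam\bigl(\pi_v(a)\cup\pi_v(b)\bigr). \]

We use a standard property of convex sets in hyperbolic spaces. There is a constant $c=c(\delta)$ such that if $p\in\pi_v(x)$ and $p'\in\pi_v(y)$ are more than $c$ apart, then every geodesic from $x$ to $y$ passes within $c$ of both $p$ and $p'$. In particular
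\begin{equation}\label{eq:lipschitz}
d(p,p')\le d(x,y)+2c\qquad\text{for all }p\in\pi_v(x),\ p'\in\pi_v(y).
\end{equation}
We now fix $L>c$, depending only on $\delta$.

\begin{lemma}\label{lem:axioms}
The functions $d_v^\pi$ satisfy the projection axioms of \cite{BBF}:
\begin{enumerate}
\item $\diam\pi_v(a)\le c$;
\item if $d^\pi_v(a,b)>5c$, then $d^\pi_a(v,b)\le5c$;
\item for given $a,b$, only finitely many $v$ have $d^\pi_v(a,b)>5c$.
\end{enumerate}
\end{lemma}
\begin{proof}
A geodesic between points of $H_a$ stays in $H_a$, so it does not come within $c$ of $H_v$. This gives (1).

Choose $y\in H_b$, $x\in\pi_a(y)$ and a geodesic $[x,y]$. If $d_v^\pi(a,b)>5c$, then by (1) the projections of $x$ and $y$ to $H_v$ are more than $c$ apart. So some vertex $z$ of $[x,y]$ is within $c$ of $H_v$. As $x\in\pi_a(z)$, inequality \eqref{eq:lipschitz} puts $x$ within $3c$ of $\pi_a(v)$, and (2) follows from (1). Each vertex of $[x,y]$ is within $c$ of at most one $H_v$, which gives (3).
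\end{proof}

The next result allows us to replace approximate equalities between projection distances by exact ones.

\begin{theorem}\label{thm:BBFS}\cite[Theorem 4.1]{BBFS}
Let $\theta=55c$. There are $\bG$--equivariant functions $d_v\colon(\bV\smallsetminus\{v\})^2\to[0,\infty)$, with $|d_v-d_v^\pi|\le\theta$, such that:
\begin{enumerate}[(S1)]
\item $d_v$ is symmetric and satisfies the triangle inequality;
\item\label{S2} $d_v(a,a)\le\theta$;
\item\label{S3} if $d_a(b,v)>\theta$, then $d_v(a,w)=d_v(b,w)$ for all $w\ne v$;
\item for given $a,b$, only finitely many $v$ have $d_v(a,b)>\theta$.
\end{enumerate}
\end{theorem}

We write $a\equiv_v b$ if $d_v(a,w)=d_v(b,w)$ for all $w\neq v$. Thus \ref{S3} says that $d_a(b,v)>\theta$ implies $a\equiv_vb$. Note that $\theta$ depends only on $\delta$, and not on the filling.

\begin{definition}
A \emph{$k$--simplex} is a subset of $\bV$ with $k+1$ elements, which we orient when it is regarded as a chain. A simplex $\sigma$ is \emph{$S$--tight} if $d_v(a,b)\le S$ for all distinct $a,b\in\sigma$ and all $v\in\bV\smallsetminus\{a,b\}$.
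\end{definition}

Faces of an $S$--tight simplex are $S$--tight.

\section{Cutting simplices along deep horoballs}\label{sec:cut}

In this section we subdivide arbitrary simplices into tight ones. We use only properties (S1)--(S4). Fix a \emph{threshold} $T\ge2\theta$. The first three lemmas are close to statements in \cite{BBFS}, and we include their short proofs.

\begin{lemma}\label{lem:order}
Let $x\ne y$, and let $Y(x,y)$ be the set of $a\notin\{x,y\}$ with $d_a(x,y)>2\theta$. For distinct $a,b\in Y(x,y)$, write $a<b$ if $a\equiv_bx$ and $b\equiv_ay$. This is a total order, and it is reversed when $x$ and $y$ are exchanged. Each of the conditions $a\equiv_bx$ and $b\equiv_ay$ implies the other.
\end{lemma}
\begin{proof}
By the triangle inequality, $d_a(x,b)>\theta$ or $d_a(b,y)>\theta$. In the first case $a\equiv_bx$. Then $d_b(a,y)=d_b(x,y)>\theta$, so $b\equiv_ay$ and $a<b$. In the second case $b<a$, by symmetry. By \ref{S2} we have $x\not\equiv_by$ and $x\not\equiv_ay$. So the two alternatives exclude each other, and the last assertion holds.

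If $a<b<e$, then $d_b(a,e)=d_b(x,y)>\theta$. Hence $e\equiv_ab\equiv_ay$, and so $a<e$.
\end{proof}

The \emph{standard path} $\gamma(x,y)$ starts at $x$, visits in order the points $a$ with $d_a(x,y)>T$, and ends at $y$. It is a simple path in the complete graph on $\bV$, and $\gamma(y,x)$ is its reverse.

\begin{lemma}\label{lem:edges}
Every edge of a standard path is $T$--tight.
\end{lemma}
\begin{proof}
Suppose that $a$ immediately precedes $b$ in $\gamma(x,y)$, and that $d_v(a,b)>T$. By \ref{S3}, $v\equiv_ab$. If $a\ne x$, then $b\equiv_ay$, so
\[ d_a(x,v)=d_a(x,y)>\theta. \]
This shows that $v\neq x$ and $a\equiv_vx$. The same conclusions are trivial if $a=x$. Symmetrically, $v\ne y$ and $b\equiv_vy$. Therefore $d_v(x,y)=d_v(a,b)>T$, and by Lemma~\ref{lem:order} the point $v$ lies between $a$ and $b$ on $\gamma(x,y)$. This is a contradiction.
\end{proof}

\begin{lemma}\label{lem:two}
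For distinct $x,y,z$, there are at most two points $v\notin\{x,y,z\}$ with
\[ d_v(x,z)>\max\{2\theta,\ d_v(x,y),\ d_v(y,z)\}. \]
\end{lemma}
\begin{proof}
Suppose that $a<b<e$ are three such points, ordered in $Y(x,z)$. One of $d_b(x,y)$ and $d_b(y,z)$ exceeds $\theta$. By symmetry we may assume it is the first. Since $a\equiv_bx$, we have $d_b(y,a)>\theta$, so $b\equiv_ay$. We also have $b\equiv_az$. Hence $d_a(x,y)=d_a(x,z)$, contrary to the choice of $a$.
\end{proof}

\begin{definition}
A point $v$ is \emph{ambiguous} for the simplex $\sigma$ if there are $x,y,z\in\sigma\smallsetminus\{v\}$ with
\[ d_v(x,y)\le T,\qquad d_v(y,z)\le T,\qquad d_v(x,z)>T. \]
The simplex is \emph{unambiguous} if there is no such $v$.
\end{definition}

The points $x,y,z$ in this definition are necessarily distinct. The following lemma is the source of the factor $1+\varepsilon$ in Theorem~\ref{thm:A}.

\begin{lemma}\label{lem:rare}
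A $2$--simplex has at most six ambiguous points. For any $T_0\ge2\theta$, a $k$--simplex is unambiguous at all but at most $(k+1)^3$ of the thresholds $2^jT_0$, $j\ge1$.
\end{lemma}
\begin{proof}
If $x,y,z$ show that $v$ is ambiguous at some threshold $T\geq 2\theta$, then $v$ is one of the at most two points in Lemma~\ref{lem:two}. A $k$--simplex has $(k+1)k(k-1)/2$ ordered triples up to reversal. So there are at most $(k+1)k(k-1)$ possibilities for the triple together with $v$. This gives the first claim.

For each possibility, put $s=\max\{d_v(x,y),d_v(y,z)\}$. Then $s\le T<d_v(x,z)\le2s$, and this holds for at most one of the thresholds $2^jT_0$.
\end{proof}

For a simplex $\sigma$ of positive dimension, let $\cG(\sigma)$ be the union of the standard paths between its vertices. It is a finite connected graph.

A \emph{block} of a graph is a maximal $2$--connected subgraph or a separating edge. We recall some elementary properties of blocks in a finite connected graph. Each edge lies in exactly one block. Distinct blocks share at most one vertex. Each block of a subgraph lies in a block of the graph. For each block $B$ and each vertex $x$, all paths from $x$ to $B$ first meet $B$ at the same vertex $r_B(x)$. A simple path from $x$ to $y$ uses edges of $B$ exactly when $r_B(x)\ne r_B(y)$, and then these edges form a subpath from $r_B(x)$ to $r_B(y)$.

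Finally, if $B\neq B'$, then $r_B$ is constant on $B'$, and every vertex $x$ satisfies $r_B(x)=r_B(B')$ or $r_{B'}(x)=r_{B'}(B)$. Consequently:
\begin{equation}\label{eq:oneblock}\tag{$*$}
\text{for a set of at least three vertices, at most one $r_B$ is injective on it.}
\end{equation}

\begin{lemma}\label{lem:blocks}
Let $\sigma$ be a $k$--simplex with $k\ge1$.
\begin{enumerate}
\item\label{itm:tight} The vertex set of each block of $\cG(\sigma)$ is $kT$--tight.
\item\label{itm:cut} If $x,y\in\sigma$ and two consecutive edges of $\gamma(x,y)$ lie in the same block of $\cG(\sigma)$, then their common vertex is ambiguous for $\sigma$.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix $v\in\bV$. We first claim that each vertex $a\ne v$ of $\cG(\sigma)$ satisfies $a\equiv_vx_a$ for some $x_a\in\sigma\smallsetminus\{v\}$. This is clear if $a\in\sigma$. Otherwise $d_a(x,y)>2\theta$ for some $x,y\in\sigma$. If $v=x$, then \ref{S3} gives $a\equiv_vy$, and similarly if $v=y$. If $v\notin\{x,y\}$, then $d_a(x,v)>\theta$ or $d_a(y,v)>\theta$, and again \ref{S3} applies.

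Let $a,b\ne v$ be distinct vertices of a block. They are joined by a path in the block which avoids $v$. Replace each vertex $u$ of this path by $x_u$, and remove loops. By Lemma~\ref{lem:edges}, we obtain a sequence of at most $k+1$ points from $x_a$ to $x_b$ in which consecutive terms have $d_v\le T$. If the sequence has a single term, then $d_v(a,b)\le\theta$. In any case $d_v(a,b)=d_v(x_a,x_b)\le kT$, which proves \eqref{itm:tight}.

For \eqref{itm:cut}, let $a,v,b$ be consecutive vertices of $\gamma(x,y)$ in one block. Then $a\equiv_vx$ and $b\equiv_vy$, so $d_v(x_a,x_b)=d_v(x,y)>T$. The sequence just constructed shows that the relation $d_v\le T$ is not transitive on $\sigma\smallsetminus\{v\}$. So $v$ is ambiguous.
\end{proof}

\begin{proposition}\label{prop:theta}
There is a $\bG$--equivariant chain map $\Theta_T\colon C_*(\bV)\to C_*(\bV)$, equal to the identity in degree $0$, with the following properties for each $k$--simplex $\sigma$, $k\ge1$.
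\begin{enumerate}
\item\label{itm:support} $\Theta_T(\sigma)$ is a linear combination of $kT$--tight simplices.
\item\label{itm:bounded} If $k\ge2$, then $|\Theta_T(\sigma)|\le10\,(k+1)!$.
\item\label{itm:one} If $k\ge2$ and $\sigma$ is unambiguous, then $|\Theta_T(\sigma)|\le1$.
\item\label{itm:fixed} If $\sigma$ is $T$--tight, then $\Theta_T(\sigma)=\sigma$.
\end{enumerate}
\end{proposition}
\begin{proof}
We identify each block with its vertex set. We define $\Theta=\Theta_T$ by induction on $k$, in such a way that
\[ \Theta(\sigma)\in\bigoplus_BC_k(B), \]
where $B$ runs over the blocks of $\cG(\sigma)$. The sum is direct for $k\ge1$, because distinct blocks share at most one vertex.

Let $\Theta[x,y]$ be the sum of the oriented edges of $\gamma(x,y)$. Now let $k\ge2$. The blocks of the faces of $\sigma$ lie in blocks of $\cG(\sigma)$, so we can write the cycle $\Theta(\partial\sigma)$ as $\sum_Bz_B$ with $z_B\in C_{k-1}(B)$. Each $z_B$ is a cycle. For $k\ge3$ this follows from directness of the sum in degree $k-2$. For $k=2$ it holds because a $1$--cycle in a graph is a combination of simple circuits, each of which lies in one block. Set
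\[ \Theta(\sigma)=\sum_B\frac1{\#B}\sum_{b\in B}[b,z_B], \]
where $[b,\cdot]$ denotes coning from $b$. Then $\partial\Theta(\sigma)=\Theta(\partial\sigma)$ and $|\Theta(\sigma)|\le|\Theta(\partial\sigma)|$. No choices were made, so $\Theta$ is alternating and equivariant. Item \eqref{itm:support} follows from Lemma~\ref{lem:blocks}\eqref{itm:tight}.

For \eqref{itm:bounded}, first let $k=2$. The chain $z_B$ is the signed sum of the subpaths in $B$ of the three sides of $\sigma$. If we replace each such subpath by the single edge joining its endpoints, we obtain $\partial(r_B\sigma)$. By \eqref{eq:oneblock}, $\sum_B|\partial(r_B\sigma)|\le3$. Replacing a subpath with $m\ge1$ interior vertices changes the chain by norm at most $m+2\le3m$. These interior vertices are ambiguous, by Lemma~\ref{lem:blocks}\eqref{itm:cut}. By Lemma~\ref{lem:rare} there are at most six of them on each side. Hence
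\[ |\Theta(\sigma)|\le3+3\cdot18\le60. \]
The bound for larger $k$ follows by induction, since a $k$--simplex has $k+1$ facets.

Now suppose that $\sigma$ is unambiguous. We claim that each face $\tau$ of $\sigma$ of positive dimension satisfies
\begin{equation}\label{eq:formula}
\Theta(\tau)=\sum_Br_B(\tau),
\end{equation}
where $B$ runs over the blocks of $\cG(\sigma)$. By Lemma~\ref{lem:blocks}\eqref{itm:cut}, a path $\gamma(x,y)$ with $x,y\in\sigma$ uses at most one edge of each block. This gives \eqref{eq:formula} for edges. It also shows that, for any face $\tau$, the edges of $\cG(\tau)$ in $B$ have their endpoints in the set $r_B(\tau)$.

Let $\tau$ have dimension $l\ge2$, and assume \eqref{eq:formula} for its facets. The two sides of \eqref{eq:formula} then have the same boundary, and both lie in $\bigoplus_BC_l(r_B(\tau))$. Each set $r_B(\tau)$ has at most $l+1$ elements, so the boundary operator is injective on this direct sum. The claim follows.

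Item \eqref{itm:one} follows from \eqref{eq:formula} and \eqref{eq:oneblock}. Finally, a $T$--tight simplex is unambiguous, and $\cG(\sigma)$ is the complete graph on $\sigma$. This graph is a single block, so \eqref{eq:formula} gives \eqref{itm:fixed}.
\end{proof}

\section{Proof of Theorem~\ref{thm:A}}

We keep the constants $\delta,c,L,\theta$, which depend only on $(G,\cP)$ and the generating set. We show next that tight simplices lift to $V$. The \emph{feet} of a simplex $\sigma$ of positive dimension are the vertices in
\[ \Phi(\sigma)=\bigcup_{a,b\in\sigma,\ a\ne b}\pi_a(b)\subset\bX. \]

\begin{lemma}\label{lem:shallow}
Let $S\ge\theta$ and $D=L+S+3\theta+2\delta$. If $\sigma$ is $S$--tight, then every geodesic between two feet of $\sigma$ has depth at most $D$.
\end{lemma}
\begin{proof}
Let $y\in H_a$ and $y'\in H_b$ be feet, where $a,b\in\sigma$ may be equal. Fix $v\in\bV$, and choose $p\in\pi_v(y)$ and $p'\in\pi_v(y')$.

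If $v\ne a$, then $p\in\pi_v(a)$. If $v=a$, then $p=y$, which lies in $\pi_v(e)$ for some $e\in\sigma\smallsetminus\{v\}$. The same applies to $p'$. So $p$ and $p'$ have depth $L$, and $d(p,p')\le d_v^\pi(e,e')$ for some $e,e'\in\sigma\smallsetminus\{v\}$. By tightness, $d(p,p')\le S+\theta$.

Every point of $[y,y']$ is within $2\delta$ of $[y,p]\cup[p,p']\cup[p',y']$. The first and last of these geodesics meet $H_v$ only at $p$ and $p'$, and the middle one has depth at most $L+S+\theta$. It follows that $[y,y']$ contains no point of $H_v$ of depth greater than $D$. As $v$ was arbitrary, the lemma follows.
\end{proof}

Let $C^S_*(\bV)$ be the subcomplex of $C_*(\bV)$ spanned by the $S$--tight simplices.

\begin{lemma}\label{lem:lift}
Let $S\geq\theta$. For all sufficiently long fillings, there is a $\bG$--invariant chain map $\Lambda\colon C_*^S(\bV)\to C_*(V)_G$ which takes each simplex to the class of a single simplex.
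\end{lemma}
\begin{proof}
Take $D$ as in Lemma~\ref{lem:shallow}, and apply Theorem~\ref{thm:filling} with $R>D+10\delta$.

Consider a geodesic triangle in $\bX$ of depth at most $D$, possibly degenerate. Joining corresponding points on its sides cuts it into loops of length at most $10\delta$, each of which meets the triangle. These loops lift to closed loops, by Remark~\ref{rem:lifting}. Hence so does the triangle.

Let $\sigma$ be $S$--tight of positive dimension. Choose a lift to $X$ of one foot, and lift every other foot by lifting a geodesic to it from the first. By Lemma~\ref{lem:shallow} and the previous paragraph, every geodesic between two feet lifts to a path between the lifted feet. In particular this lift of $\Phi(\sigma)$ is well defined up to the action of $K$.

A geodesic between two feet in $H_a$ stays in $H_a$. So the lifts of the feet in $H_a$ all lie in one set $H_{\tilde a}\subset X$, where $q(\tilde a)=a$. Define
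\[ \Lambda[a_0,\dots,a_k]=[\tilde a_0,\dots,\tilde a_k], \]
and send a $0$--simplex to any of its preimages. This is well defined modulo $K$. It is compatible with faces, because $\Phi(\tau)\subset\Phi(\sigma)$ when $\tau\subset\sigma$. Translating $\sigma$ by an element of $\bG$ translates the lift by an element of $G$, so $\Lambda$ is invariant.
\end{proof}

\begin{lemma}\label{lem:inverse}
Let $\tau\subset V$ be a simplex of positive dimension. There is a $T_\tau\geq\theta$ with the following property. For each $S\ge T_\tau$ and all sufficiently long fillings, $q$ is injective on $\tau$, the simplex $q(\tau)$ is $T_\tau$--tight, and $\Lambda(q\tau)=\tau$ in $C_*(V)_G$.
\end{lemma}
\begin{proof}
For $a\in\tau$, choose a vertex $z_a\in H_a\subset X$ of depth $L$. Let $\rho$ be the diameter of the set of these vertices. It does not depend on the filling, and it bounds the diameter of the set of images $\bar z_a=q(z_a)$.

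Once the filling is long enough, Remark~\ref{rem:lifting} shows that each geodesic from $\bar z_a$ to $\bar z_b$ lifts to a path from $z_a$ to $z_b$. If $q(a)=q(b)$, this geodesic stays in $H_{q(a)}$, so $z_b\in H_a$ and $a=b$. Thus $q$ is injective on $\tau$.

By \eqref{eq:lipschitz} and Lemma~\ref{lem:axioms}(1), we have $d_v^\pi(qa,qb)\le\rho+4c$ for all $v\notin\{qa,qb\}$. So $q(\tau)$ is $T_\tau$--tight for $T_\tau=\rho+2\theta$. For the same reasons, each foot in $H_{q(a)}$ is within $\rho+3c$ of $\bar z_a$.

The feet and the points $\bar z_a$ therefore form a set whose diameter is bounded independently of the filling. For long fillings, all geodesic triangles with vertices in this set lift to closed loops. We may then choose the lift of $\Phi(q\tau)$ so that it extends to this set with $\bar z_a$ lifting to $z_a$ for every $a$. A foot in $H_{q(a)}$ is joined to $\bar z_a$ by a geodesic in $H_{q(a)}$, so its lift lies in $H_a$. Hence $\Lambda(q\tau)=\tau$.
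\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
The inequality $\|q_*\alpha\|\le\|\alpha\|$ holds because $q$ takes each simplex to a simplex or to zero.

For the other inequality, choose cycles $z_1,\dots,z_r\in C_n(V)_G$ representing a basis of $A$. They involve finitely many simplices $\tau$. Choose $T_0\ge2\theta$ larger than all the corresponding constants $T_\tau$ of Lemma~\ref{lem:inverse}. Choose an integer $J$ with
\[ \frac{10\,(n+1)!\,(n+1)^3}{J}\le\varepsilon, \]
and put $T_j=2^jT_0$ and $S=(n+1)T_J$. None of these constants depends on the filling.

Now take any filling long enough for Lemmas~\ref{lem:lift} and~\ref{lem:inverse} to hold, for this $S$ and these simplices $\tau$. By Proposition~\ref{prop:theta}\eqref{itm:support}, in degrees at most $n+1$ the maps $\Theta_{T_1},\dots,\Theta_{T_J}$ take values in $C_*^S(\bV)$. In those degrees we obtain a chain map
\[ \Psi=\frac1J\sum_{j=1}^J\Lambda\circ\Theta_{T_j}\colon C_*(\bV)_{\bG}\longrightarrow C_*(V)_G. \]

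Let $\sigma$ be an $n$--simplex in $\bV$. By Lemma~\ref{lem:rare}, it is unambiguous at all but at most $(n+1)^3$ of the thresholds $T_j$. Proposition~\ref{prop:theta}\eqref{itm:bounded} and \eqref{itm:one} give
\[ |\Psi(\sigma)|\le1+\frac{(n+1)^3}{J}\cdot10\,(n+1)!\le1+\varepsilon. \]
So the induced map $\Psi_*\colon H_n^{\id}(\bG,\overline\cP)\to H_n^{\id}(G,\cP)$ increases seminorms by a factor of at most $1+\varepsilon$.

Each simplex of $q(z_i)$ is $T_0$--tight. By Proposition~\ref{prop:theta}\eqref{itm:fixed} and Lemma~\ref{lem:inverse}, we have $\Psi(qz_i)=z_i$. Hence $\Psi_*q_*$ is the identity on $A$, and for $\alpha\in A$,
\[ \|\alpha\|=\|\Psi_*q_*\alpha\|\le(1+\varepsilon)\|q_*\alpha\|.\qedhere \]
\end{proof}

\section{Proof of Theorem~\ref{thm:B}}\label{sec:B}

It remains to translate Theorem~\ref{thm:A} into topology. Homology has real coefficients in this section.

Let $Z$ be a connected countable CW complex whose fundamental group $\Gamma$ acts on a nonempty set $W$. Choose an equivariant map of sets $\phi\colon\widetilde Z\to W$. Applying $\phi$ to the vertices of singular simplices defines a map
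\[ \phi_*\colon H_n(Z)\to H_n(W;\Gamma) \]
which does not increase seminorms. The usual prism homotopy shows that $\phi_*$ does not depend on $\phi$.

\begin{lemma}\label{lem:amenable}
If the stabilizers of the points of $W$ are amenable, then $\phi_*$ preserves seminorms.
\end{lemma}
\begin{proof}
The complex of bounded, alternating, $\Gamma$--invariant cochains on $W$ computes the bounded cohomology of $\Gamma$, and hence of $Z$, isometrically. The isomorphism is induced by $\phi$. These are theorems of Gromov and Ivanov; see \cite[Chapters 4 and 5]{Frigerio}. On both sides, the seminorm of a homology class is the supremum of its pairings with bounded cocycles of norm at most $1$ \cite[Chapter 6]{Frigerio}.
\end{proof}

Now let $M$ be as in Theorem~\ref{thm:B}. The set $V$ is the set of boundary components of $\widetilde M$. Choose $\phi\colon\widetilde M\to V$ so that it sends each point of a boundary component to that component. Simplices of positive dimension in $\partial M$ are then sent to zero. Since $n\ge2$, we get a map $H_n(M,\partial M)\to H_n^{\id}(G,\cP)$, again independent of the choice. We define $[M]_{\id}$ to be the image of the fundamental class.

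\begin{lemma}\label{lem:relative}
If the $P_i$ are amenable, then $\|M\|_{\id}=\|M,\partial M\|$.
\end{lemma}
\begin{proof}
The inequality $\|M\|_{\id}\le\|M,\partial M\|$ is immediate. For the converse, let $\beta$ be a bounded relative $n$--cocycle of norm at most $1$, and let $\eta>0$. As in Lemma~\ref{lem:amenable}, the class of $\beta$ in $H_b^n(M)$ is represented by $\phi^*\beta'$, where $\beta'$ is an alternating invariant cocycle on $V$ of norm at most $1+\eta$. The cocycle $\phi^*\beta'$ vanishes on $\partial M$.

Since $H_b^{n-1}(\partial M)=0$, the map $H^n_b(M,\partial M)\to H_b^n(M)$ is injective. Thus $\beta$ and $\phi^*\beta'$ have the same relative class, and
\[ \langle\beta,[M,\partial M]\rangle=\langle\beta',[M]_{\id}\rangle\le(1+\eta)\|M\|_{\id}. \]
Take the supremum over $\beta$ and let $\eta\to0$.
\end{proof}

\begin{lemma}\label{lem:fillingclass}
Let $Z$ be a filling of $M$, and let $(\bG,\overline\cP)$ be the Dehn filling with the same kernels. If the groups $\bP_i$ are amenable, then $\|Z\|=\|q_*[M]_{\id}\|$.
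\end{lemma}
\begin{proof}
By van Kampen's theorem, $\pi_1Z=\bG$. The preimage of $M$ in $\widetilde Z$ is $K\backslash\widetilde M$, and the components of the preimages of the mapping cylinders correspond to the points of $\bV$. So $\phi$ descends to a map $K\backslash\widetilde M\to\bV$, which we extend to $\widetilde Z$ by making it constant on each of these components.

The fundamental class of $Z$ is represented by a relative fundamental cycle of $M$ plus a chain in the mapping cylinders. The latter chain is sent to zero. Hence $[Z]$ is sent to $q_*[M]_{\id}$, and Lemma~\ref{lem:amenable} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Part \eqref{itm:B2} follows from Theorem~\ref{thm:A} together with Lemmas~\ref{lem:relative} and~\ref{lem:fillingclass}.

For part \eqref{itm:B1}, let $G_k=\pi_1M_k\lhd G$. Consider the Dehn filling $\bG=G/K$ with kernels $N_i=P_i\cap G_k$. The group $K$ is generated by the stabilizers in $G_k$ of the boundary components of $\widetilde M$. Therefore $\Gamma=G_k/K$ is the fundamental group of $\coneoff{M}_k$, and it has index $d_k$ in $\bG$.

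Apply Lemma~\ref{lem:fillingclass} to the manifold $M_k$ and its cone-off. It shows that $\|\coneoff{M}_k\|$ is the seminorm of the image $\beta$ of $[M_k]_{\id}$ in $H_n(\bV;\Gamma)$.

The projection $H_n(\bV;\Gamma)\to H_n(\bV;\bG)$ does not increase seminorms, and it takes $\beta$ to $d_k\,q_*[M]_{\id}$. The transfer in the other direction increases seminorms by a factor of at most $d_k$, and it takes $q_*[M]_{\id}$ to $\beta$. Hence
\[ \|\coneoff{M}_k\|=d_k\,\|q_*[M]_{\id}\|. \]
The right-hand side is at most $d_k\|M\|_{\id}$. By hypothesis the kernels $P_i\cap G_k$ eventually miss any finite subset of $G\smallsetminus\{1\}$, so Theorem~\ref{thm:A} gives the limit.
\end{proof}

\end{document}
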